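\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newcommand{\co}{\mathcal{O}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\cj}{\mathcal{J}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{conj}[thm]{Conjecture}

\title{On the irreducibility of Brill--Noether loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
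When $\rho=g-(r+1)(g-d+r)$ is negative, the curves of genus $g$ that carry a $\fg^r_d$ form a proper closed subset of $\cm_g$, the Brill--Noether locus. Pflueger showed that it contains a family of the expected codimension $-\rho$ when $-\rho$ is not too large. We prove that the whole locus is irreducible, of that codimension, whenever $0<-\rho\le g/500$. This range is uniform in $r$, and it is optimal up to the value of the constant. We also prove that the space of pairs consisting of a curve and a line bundle of degree $d$ with at least $r+1$ sections is irreducible when $0<-\rho\le g/(500r)$.
\end{abstract}

\section{Introduction}\label{intro}

We work over $\mathbf C$. Moduli spaces are stacks, cycles and cohomology have rational coefficients, and a \emph{subvariety} is closed and irreducible.

Let $\cw^r_{d,g}$ be the space of pairs $(C,L)$, where $C$ is a smooth curve of genus $g$ and $L$ is a line bundle of degree $d$ with $h^0(L)\ge r+1$. Its image $\cm^r_{d,g}\subseteq\cm_g$ is the \emph{Brill--Noether locus}. When
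\[
\rho=g-(r+1)(g-d+r)
\]
is negative, the simplest thing that could happen is that $\cm^r_{d,g}$ is irreducible of codimension $-\rho$. Pflueger \cite[Theorem 1.1]{P13} proved that if $0>\rho\ge-\frac{r}{r+2}g+3r-3$, then \emph{some} component of $\cw^r_{d,g}$ has dimension $3g-3+\rho$ and an image of codimension $-\rho$. His theorem does not limit the number or the size of the other components. We show that, in a range that is still linear in $g$, his component accounts for every curve that carries a $\fg^r_d$.

\begin{thm}\label{main}
Let $g,d,r$ be positive integers with $g-d+r\ge2$ and $0>\rho\ge-g/500$. Then $\cm^r_{d,g}$ is irreducible of codimension $-\rho$.

Moreover, exactly one component of $\cw^r_{d,g}$ has an image of codimension at most $g/500$ in $\cm_g$. This component is generically smooth of dimension $3g-3+\rho$, it is generically finite over $\cm^r_{d,g}$, and its general member has exactly $r+1$ sections.
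\end{thm}

\begin{cor}\label{whole}
If in addition $\rho\ge-g/(500r)$, then $\cw^r_{d,g}$ itself is irreducible, of dimension $3g-3+\rho$.
\end{cor}

The orders of magnitude $g$ and $g/r$ cannot be improved (examples \ref{egM} and \ref{egW}). We do not obtain the best constant. We expect that $1/500$ can be replaced by any number less than $1/2$ in the first assertion of theorem \ref{main}.

Limit linear series give information about an arbitrary component only if its closure is known to contain suitable reducible curves. We produce such curves from the positivity of the Hodge bundle and from Harer's stability theorem. One component of the limit curve is beyond our control, and the limit line bundle may acquire new sections on it. The main step is to show that each time we split off a piece of small genus, either the family becomes less special, or the number of new sections grows at a definite rate. Neither can go on for long, and this rules out excess dimension. We then move the Brill--Noether conditions across a node, one at a time, until every component has arrived at the same smooth point of the boundary.

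Section \ref{context} reviews earlier work and the examples that limit the theorem. Section \ref{twisted} recalls twisted Weierstrass points and their limits. Section \ref{small} studies arbitrary subvarieties of small codimension in the moduli of curves. Section \ref{nonneg} treats partitions of size at most $g$, and section \ref{excess} contains the induction just described. Section \ref{series} proves theorem \ref{main} and corollary \ref{whole}.

\section{Background and conjectures}\label{context}

Pflueger \cite{P23} extended his existence theorem to $\rho\ge-g+3$, and asymptotically much further; see also Teixidor i Bigas \cite{T}. We will use the following general result of Steffen \cite{S}: if $\rho<0$, then every component of $\cm^r_{d,g}$ has codimension at most $-\rho$.

The closest predecessor of theorem \ref{main} is the theorem of Eisenbud and Harris \cite{EH89}, which together with Steffen's gives irreducibility for $\rho=-1$. For $\rho=-2$, Edidin \cite{E} showed that there is no divisorial component, and Choi and Kim \cite{CK} observed that the locus is irreducible if also $r=2$. Haburcak and Teixidor i Bigas \cite{HT} study irreducibility for $r=2$ in general. They also show that $\cm^r_{g-1,g}$ is reducible for $r\ge3$ and $g=\binom{r+2}2$, where $-\rho=g-r-1$. See \cite{V} for a survey.

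The following standard examples show that our ranges have the right order.

\begin{eg}\label{egM}
If $d\ge2r$, then $\cm^r_{d,g}$ contains the hyperelliptic locus, so it has codimension less than $-\rho$ once $-\rho\ge g-1$. For $r=2$ the failure comes sooner. If $k=\lceil g/4\rceil$, then $\cm^2_{2k,g}$ contains the $k$-gonal locus, whose codimension $g-2k+2$ is less than $-\rho=2g-6k+6$. Here $-\rho\le g/2+6$.
\end{eg}

\begin{eg}\label{egW}
Let $r\ge2$ and $2r\le d\le g-1$. Hyperelliptic curves contribute a subvariety of dimension $2g-1+d-2r$ to $\cw^r_{d,g}$. This exceeds $3g-3+\rho$ when $-\rho\ge g-d+2r-1$, and in particular when $-\rho\ge2g/(r-1)$.
\end{eg}

\begin{conj}
If $g-d+r\ge 2$ and $0<-\rho<g/2$, then $\cm^r_{d,g}$ is irreducible of codimension $-\rho$.
\end{conj}

For $r=2$ this is the range $d>(g+4)/2$ that appears in \cite{HT}.

\section{Twisted Weierstrass points and their limits}\label{twisted}

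Let $\cj_g$ be the space of triples $(C,p,L)$ with $(C,p)\in\cm_{g,1}$ and $\deg L=g-1$. Write $L_n=L(-np)$ and $L^*=K_C\otimes L^{-1}$. Let $\alpha_1>\alpha_2>\cdots$ be the orders at $p$ of the rational sections of $L$ that are regular away from $p$. The numbers $P_i=\alpha_i+i$ form a partition $P(C,p,L)$, the twisted Weierstrass partition of \cite{P13}.

We identify a partition $P$ with its set of boxes $\{(i,j):1\le j\le P_i\}$. The box $(i,j)$ lies on \emph{diagonal} $j-i$, and a \emph{corner} is a box whose removal leaves a partition. For $a,b\ge1$,
\[
(a,b)\in P(C,p,L)\iff h^0(L_{b-a})\ge a\iff h^1(L_{b-a})\ge b .
\]
So diagonal $n$ contains $\min(h^0(L_n),h^1(L_n))$ boxes, and $L^*$ has the transposed partition.

Let $\cv_g(P)\subseteq\cj_g$ be the locus where the partition contains $P$. For $m\gg0$, the subspace $H^0(L(mp))$ of $H^0(L(mp)/L(-mp))$ defines, locally on $\cj_g$, a \emph{classifying map} to a Grassmannian. The locus $\cv_g(P)$ is the preimage of a Schubert variety, so its components have codimension at most $|P|$.

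For a subvariety $Y\subseteq\cj_g$, let $P(Y)$ be the partition at a general point. Let $\kappa(Y)$ be the codimension of the image of $Y$ in $\cm_{g,1}$, and let $f(Y)$ be the dimension of a general fiber over this image. Put
\[
e(Y)=\codim Y-g=\kappa(Y)-f(Y).
\]

\begin{defn}
Regard $\sum_nH^0(L_n)\otimes H^0(L_n^*)$ as a space of rational sections of $L\boxtimes L^*$ on $C\times C$. An \emph{obstruction} is a nonzero element of this space that vanishes to order at least $2$ along the diagonal. A point of $\cj_g$ is \emph{regular} if it has no obstruction.
\end{defn}

\begin{lemma}\label{regular}
\begin{enumerate}
\item Regularity is an open condition. At a regular point of $\cv_g(P)$, this locus is normal of codimension $|P|$, and its general nearby point has partition $P$.
\item The partition of a point that is not regular contains the partition $(3,2,1)$.
\end{enumerate}
\end{lemma}

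\begin{proof}
The space in the definition is the conormal space of the Schubert cell. The tangent space of $\cj_g$ is $H^1(\Sigma)$, where $\Sigma$ is the sheaf of differential operators of order at most $1$ on $L$ whose symbol vanishes at $p$. The codifferential of the classifying map sends $s\otimes t$ to the section $D\mapsto t\,Ds$ of $K\otimes\Sigma^\vee$; this is \cite[XXI.5]{ACG} applied to each $L_n$. So a point is regular if and only if the classifying map is transverse to the cell there. Part 1 follows, since Schubert varieties are normal and are locally products along each cell.

For part 2, choose sections $s_i$ of $L$ and $t_j$ of $L^*$ that realize the successive orders at $p$. An obstruction is a combination of the $s_i\otimes t_j$ with $(i,j)$ in the partition. Its part of lowest degree at $(p,p)$ is a homogeneous Laurent polynomial divisible by $(z_1-z_2)^2$, so it has at least three terms. These give three boxes with $i$ strictly increasing and $j$ strictly decreasing.
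\end{proof}

Over curves of compact type, $\cj_g$ extends to a smooth proper family. Its fiber over a curve with components $C_v$ of genus $g_v$ is $\prod\Pic^{g_v-1}(C_v)$. Closures $\ov Y$ are taken in this family. An \emph{arc} is a family over $\mathbf C[[t]]$ with smooth generic fiber; we make finite base changes without comment. If $L$ tends to $(L_v)$ along an arc, then a suitable limit line bundle has a filtration with quotients $L_v$, so
\begin{equation}\label{semi}
h^0(L)\le\sum h^0(L_v).
\end{equation}
As in \cite{EH86}, an $m$-dimensional space of rational sections of $L$ has an \emph{aspect} on each $C_v$, which is an $m$-dimensional space of rational sections of $L_v$. In our normalization, the $i$th largest order on one side of a node and the $i$th smallest order on the other side have sum at least $-1$.

Let $V$ be an $m$-dimensional space of rational sections with orders $\alpha_1>\dots>\alpha_m$ at a point $p$ and $\beta_1<\dots<\beta_m$ at a point $p'$. The \emph{shape} of $V$ is the set of boxes $(i,j)$ with $i\le m$ and $1\le j\le\alpha_i+i$. The \emph{defect} of $V$ is $\sum\max(0,i-1-\beta_i)$. The defect does not increase on passing to a subspace or to a limit.

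\begin{lemma}\label{collide}
Suppose that the special fiber of an arc contains a smooth curve $C'$, which meets the rest of the fiber only at a point $x$ of a rational component. Suppose that the other special points of this component are $p$ and $p'$. If a space of sections has poles only at marked points, none of which lies on $C'$, and if its aspect on the rational component has shape $\nu$ and defect $\delta$, then the partition of $C'$ at $x$ contains all but at most $\delta$ boxes of $\nu$.
\end{lemma}

\begin{proof}
Choose a basis of the aspect with distinct orders $\alpha_i$ at $p$ and distinct orders $-1-\gamma_i$ at $x$. Consider the $l$ basis elements with $\alpha_i>\gamma_i$. Their Wronskian is a rational section of a line bundle of degree $-l^2$. Its orders at $p$ and $x$ add up to $\sum(\alpha_i-\gamma_i)-l^2$, and its order at $p'$ is at least $-\delta$. Hence $\sum\max(0,\alpha_i-\gamma_i)\le\delta$. Sorting the $\gamma_i$ into decreasing order does not increase this sum. After sorting, compatibility at $x$ gives $\gamma_i+i\le P_i$, where $P$ is the partition of $C'$.
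\end{proof}

\section{Subvarieties of small codimension}\label{small}

We repeatedly use Hopf's observation that a bilinear map without zero divisors induces a finite morphism on the product of the two projective spaces.

\begin{lemma}\label{mult}
Let $C$ be smooth of genus $g$, let $D_0$ be $0$ or $p+q$, and let $N\subseteq H^0(2K+D_0)$ have dimension at most $g-2$. Let $\eta\in H^0(K+D_0)$ and $\omega\in H^0(K)$ be general.
\begin{enumerate}
\item $\eta H^0(K)\cap N=0$.
\item If $|K+D_0|$ is birational, then $\eta H^0(K)+\omega H^0(K)$ meets $N$ trivially. Its dimension is $2g-1$ if $D_0=0$, and $2g$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
The preimage of $\mathbf PN$ in $|K+D_0|\times|K|$ has dimension at most $g-3$, which gives part 1. So $N$ injects into the sections on the divisor $D$ of $\eta$. Let $U$ be the restriction of $H^0(K)$ to $D$; its dimension is $g-1$ or $g$. By the general position theorem \cite[III.1]{ACGH}, a nonzero element of $U$ vanishes at fewer than half of the points of $D$. Thus multiplication on $U$ has no zero divisors. The same count now gives $\omega U\cap N|_D=0$, and $\dim\omega U=\dim U$.
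\end{proof}

The next lemma lets us decide on which components of a limit curve the line bundle moves.

\begin{lemma}\label{spread}
Let $Y\subseteq\cj_g$ be a subvariety with $\kappa(Y)\le g-2$. Let $\bigcup C_v$ be a curve of compact type in the closure of its image. Write $f(Y)=\sum f_v$ with $0\le f_v\le g_v$. Then the fiber of $\ov Y$ over this curve contains a subvariety whose image in each $\Pic^{g_v-1}(C_v)$ has dimension at least $f_v$.
\end{lemma}

\begin{proof}
It is enough to show that the class of a general fiber of $Y$ is a multiple of a power of the theta class. A limit of general fibers then has positive degree against $\prod\theta_v^{f_v}$, where $\theta_v$ is the theta class of $C_v$, and so does one of its components.

Let $C$ be general in the image of $Y$ in $\cm_g$. Let $T\subseteq H^1(T_C)$ be the tangent space of this image, and $N\subseteq H^0(2K)$ its annihilator. Let $H=H^1(C,\mathbf C)$, and let $\fg\subseteq\mathfrak{sp}(H)$ be the annihilator of the class of the fiber. This class remains a Hodge class along $Y$. So $\fg$ contains the Hodge grading operator, the maps $\xi:H^{1,0}\to H^{0,1}$ for $\xi\in T$, and their conjugates. We show that $\fg=\mathfrak{sp}(H)$, whose invariants in $\bigwedge H$ are spanned by the powers of theta.

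Suppose that $H_1$ is a proper nonzero submodule. It is graded, and after conjugating we may assume that $\dim H_1^{1,0}\ge\dim H_1^{0,1}$. The product of $H_1^{1,0}$ with the annihilator of $H_1^{0,1}$ in $H^0(K)$ lies in $N$. These two spaces are nonzero and their dimensions add up to at least $g$, so $\dim N\ge g-1$, which is false. Thus $H$ is irreducible and $\fg$ is semisimple.

By lemma \ref{mult}, $T\omega=H^{0,1}$ for general $\omega\in H^{1,0}$. Then $[\ov T,T]\omega=H^{1,0}$, so $\fg\omega=H$. Hence all invariant polynomials on $H$ are constant. Define $m(v,v')\in\fg$ by $\tr(m(v,v')X)=\langle Xv,v'\rangle$ for $X\in\fg$. The invariant quartic $\tr(m(v,v)^2)$ must vanish. Let $v$ have the highest weight $\chi$, and let $v'$ have weight $-\chi$, with $\langle v,v'\rangle=1$. If $2\chi$ were not a root, then $m(v+v',v+v')$ would be the Cartan element dual to $2\chi$, whose square has positive trace. So $2\chi$ is a root. The only roots that are twice a weight are the long roots of type $C_n$, $n\ge1$. Therefore $H$ is the standard representation of a symplectic Lie algebra.
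\end{proof}

We now recall some facts about the Chern classes $\lambda_i$ of the Hodge bundle on $\ov\cm_{g,n}$. The class $\lambda_g$ vanishes on the boundary divisor of curves with a non-separating node, and $\lambda_g\lambda_{g-1}$ vanishes on the normalization of every boundary divisor of $\ov\cm_g$ \cite{F}. For $\omega\in H^0(K)$, let $\Omega_\omega$ be the semipositive $(1,1)$-form $\xi\mapsto\|\xi\omega\|^2$. At a smooth curve, its kernel is the annihilator of $\omega H^0(K)$. By Griffiths' curvature formula, the $i$th Segre form $\sigma_i$ of the Hodge metric is a positive multiple of the average of $\Omega_\omega^i$ over unit vectors $\omega$. By Mumford's relation it represents $\lambda_i$. Fix an ample class $A$ with K\"ahler form $\alpha$. If a subvariety $S$ meets the compact type locus, then the intersection numbers of $A$ and the $\lambda_i$ on $S$ are obtained by integrating these forms over the set $S^\circ$ of its smooth points of compact type (\cite{M}, \cite[\S5]{Ko}).

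Let $\cm^1_g$ be the space of smooth pointed curves with a nonzero tangent vector at the marked point.

\begin{defn}
A closed subset of $\cm_{g,1}$ is \emph{$k$-essential} if it contains a subvariety of codimension $k$ in $\cm_{g,1}$ whose class has nonzero pullback to $H^{2k}(\cm^1_g)$. A closed subset of $\cj_g$ is $k$-essential if its image is.
\end{defn}

\begin{prop}\label{harer}
\begin{enumerate}
\item If a subvariety $Z\subseteq\cm_g$ has codimension $k$ and $g\ge3k+3$, then its preimage in $\cm_{g,1}$ is $k$-essential.
\item Let $Z\subseteq\cm_{g,1}$ be $k$-essential, with $k\ge1$, and let $3k\le h<g$. Fix a stable twice-marked curve $(G,q,p)$ of genus $g-h$. Then the set of $(C,x)\in\cm_{h,1}$ such that $(C\cup_{x=q}G,p)\in\ov Z$ is $k$-essential.
\end{enumerate}
\end{prop}

\begin{proof}
We use Harer stability in the following form \cite[Theorems 1.1 and 1.2]{W}: the maps $H^{2k}(\cm_g)\to H^{2k}(\cm_g^1)\to H^{2k}(\cm^1_h)$ are injective for $3k\le h\le g$.

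In part 1, a general curve in $Z$ is not hyperelliptic. Apply lemma \ref{mult} to the conormal space of $Z$. It shows that $\Omega_\omega^g\wedge\Omega_\eta^{g-1}$ is nonzero on the tangent space of $Z$ for general $\omega,\eta$. Hence $\int_{\ov Z}\lambda_g\lambda_{g-1}A^{g-2-k}>0$. If $[Z]$ vanished in $H^{2k}(\cm_g)$, then $[\ov Z]$ would be pushed forward from the normalized boundary \cite[8.2.8]{D}, and this number would be zero.

In part 2, let $Z_0\subseteq Z$ be as in the definition, and let $\iota:\cm_{h,1}\to\ov\cm_{g,1}$ attach $G$. The refined pullback of $\ov Z_0$ is a cycle of codimension $k$ supported on the set in question. On $\cm^1_h$, smoothing the nodes gives a homotopy from $\iota$ to the composite $\cm_h^1\to\cm_g^1\to\ov\cm_{g,1}$. So this cycle has nonzero class on $\cm_h^1$, and so does one of its components.
\end{proof}

We also need a degeneration that works in larger codimension. A \emph{chain} is a twice-marked curve $(C_1\cup\dots\cup C_n,q,p)$ made from smooth twice-marked curves $(C_v,q_v,p_v)$ of positive genus by gluing $p_v$ to $q_{v+1}$, with $q=q_1$ and $p=p_n$.

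\begin{prop}\label{chain}
Let $Z\subseteq\cm_{g,1}$ be a subvariety of codimension $\kappa\le g-2$. The closure of its preimage in $\ov\cm_{g,2}$ contains a chain with at least $g-\kappa$ components, in which no $p_v-q_v$ is torsion.
\end{prop}

\begin{proof}
Let $\theta$ be the symmetric theta class on the universal abelian variety, trivial along the zero section. Let $\vartheta$ be its canonical semipositive form, which is constant in flat real coordinates. Pull both back by $p-q$. On the compact type locus, $\theta^{g+1}=0$ \cite{DM} and
\begin{equation}\label{hain}
2\theta=\psi_p+\psi_q-\delta,
\end{equation}
where $\delta$ is the sum of the boundary divisors that separate $p$ from $q$ \cite[\S11]{H}. Use \eqref{hain} to extend $\theta$ to $\ov\cm_{g,2}$. For a subvariety $S$ of dimension $2g+m$, put $I(S)=\int_S\lambda_g\theta^gA^m$.

\emph{Step 1: $I(S)\ge\int_{S^\circ}\sigma_g\wedge\vartheta^g\wedge\alpha^m\ge0$.} If $S^\circ$ is empty, both sides vanish. Otherwise pass to a level cover. The second order theta functions define a morphism $\Phi$ from the universal abelian variety to a projective space, with hyperplane class $2\theta+\lambda_1/2$. The Fubini--Study form pulls back to $2\vartheta+\sigma_1/2+dd^cu$ with $u$ smooth. Cut $S^\circ$ with $g$ general hyperplanes under the map $\Phi(n(p-q))$, integrate $\sigma_g\wedge\alpha^m$, and average over the hyperplanes. Since $\lambda_g$ kills cycles outside the compact type locus, we get
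\[
\int_S\lambda_g\Bigl(\theta+\frac{\lambda_1}{4n^2}\Bigr)^gA^m=\int_{S^\circ}\sigma_g\wedge\Bigl(\vartheta+\frac{\sigma_1}{4n^2}+\frac{dd^cu(n(p-q))}{2n^2}\Bigr)^g\wedge\alpha^m .
\]
The form in parentheses is semipositive, and its local potentials converge locally uniformly to those of $\vartheta$. So the integrands converge weakly \cite{BT}, and the inequality follows.

\emph{Step 2: $I(S_0)>0$, where $S_0$ is the closure of the preimage of $Z$.} Let $\eta_q$ be the differential with simple poles of residues $1$ and $-1$ at $p$ and $q$, and with imaginary periods. The kernel of $\vartheta$ consists of the directions in which these periods are stationary (compare \cite{GK}). By Rauch's formula it is the annihilator of $\eta_qH^0(K)$. So it suffices to know that lemma \ref{mult}(2), applied to the conormal space of $Z$ at a general $(C,p)$, holds with $\eta=\eta_q$ for some $q$.

This is true because the pairs $(q,\eta_q)$ are Zariski dense among all pairs $(q,\eta)$ with these residues. Indeed, on the universal cover, $\eta_q=\eta'_q+\ell(\ov{a(q)})$. Here $\eta'_q$ is holomorphic in $q$, $a$ is the Abel map to $\mathbf C^g$, and $\ell:\mathbf C^g\to H^0(K)$ is a linear isomorphism. A holomorphic relation satisfied by all $(q,\eta_q)$ remains true when $\ov{a(q)}$ is replaced by $\ov{a(q')}$ for an independent point $q'$. These values include a translate of a full lattice, which is Zariski dense.

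\emph{Step 3: if $I(S)>0$, then a very general member of $S$ is a chain with no $p_v-q_v$ torsion.} A general member has compact type. On its stratum, $\theta$ is the sum of the classes $\theta_v$ of the components on the path from $q$ to $p$. We have $\theta_v^{g_v+1}=0$, and $\theta_v$ vanishes on the compact type part of $S$ if $p_v-q_v$ is torsion throughout $S$. So the path carries all of the genus and no $p_v-q_v$ is torsion. By stability, the curve is a chain.

\emph{Step 4: induction.} Suppose that $I(S)>0$ and $\dim S>2g$. Lift $S$ to $\prod\ov\cm_{g_v,2}$. There $\lambda_g\theta^g$ is a positive multiple of $\prod\lambda_{g_v}\theta_v^{g_v}$, which is killed by each $\theta_v$. So \eqref{hain} gives
\[
\lambda_g\theta^g\sum(\psi_{p_v}+\psi_{q_v})=\lambda_g\theta^g\sum\delta_v ;
\]
this is a form of the splitting formula of \cite{BSSZ}. Each $\psi$ class is nef and big with exceptional locus in the boundary \cite[Theorem 0.4]{Ke}, so its augmented base locus lies in the boundary \cite{N}. Hence on $S$ the sum of the $\psi$ classes is a positive multiple of $A$ plus an effective divisor. By step 1, some component $S'$ of some $S\cap\delta_v$ has $I(S')>0$. Its general member has more components than that of $S$. Starting from $S_0$, which has dimension $3g-1-\kappa$, we can take this step $g-1-\kappa$ times.
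\end{proof}

\section{Partitions of size at most $g$}\label{nonneg}

\begin{prop}\label{lowE}
Let $Y\subseteq\cj_g$ be a subvariety.
\begin{enumerate}
\item If $e(Y)\le0$, then $|P(Y)|\le g-f(Y)\le\codim Y$.
\item If $e(Y)\le1$, then a general point of $Y$ is regular.
\end{enumerate}
\end{prop}

\begin{proof}
Put $c=g-f(Y)=g-\kappa(Y)+e(Y)$. On a fixed pointed curve, the condition $P_1\ge j$ defines a translate of $W_{g-j}$, of codimension $j$. So the first row and the first column of $P(Y)$ have length at most $c$. If $\kappa(Y)\ge g-1$, then $c\le1+e(Y)$, and both parts follow, the second by lemma \ref{regular}.

Otherwise take a chain as in proposition \ref{chain}, with $n\ge c-e(Y)$ components. Write $c=\sum c_v$ with $0\le c_v\le g_v$. We can arrange that all $c_v\le1$, except that one of them may equal $2$ when $e(Y)=1$. By lemma \ref{spread}, $\ov Y$ has a point $(L_v)$ over this chain such that each $L_v$ is very general in a subvariety of codimension at most $c_v$. Choose an arc in $Y$ that tends to this point, together with a section that tends to $q$.

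Let $s$ be a nonzero section of $L_v$, regular away from $p_v$ and $q_v$, with orders $i$ and $j$ there. Then $L_v\in W_{g_v-1-i-j}+ip_v+jq_v$, so
\begin{equation}\label{link}
i+j\le c_v-1 .
\end{equation}
If $c_v\ge1$, equality holds for at most one $s$ up to scale. Indeed, equality forces the subvariety to be this translate of $W_{g_v-c_v}$. A general point of $W_{g_v-c_v}$ has one section, no nonzero translation preserves $W_{g_v-c_v}$, and $p_v-q_v$ is not torsion. The same statements hold for $L_v^*$.

In part 1, diagonal $m$ of $P(Y)$ has at most $h^0(L(mq-mp))$ boxes. By \eqref{semi} and \eqref{link},
\[
|P(Y)|\le\sum_v\sum_mh^0(L_v(mq_v-mp_v))\le\sum c_v=c .
\]

For part 2 we follow the method of \cite{EH83}. Suppose that there is an obstruction $X$ at the generic point of the arc. After rescaling, it has a nonzero limit $X_v$ on each $C_v\times C_v$, which vanishes doubly on the diagonal. Let $\ord_xX_v$ be the lowest total degree in its expansion at $(x,x)$. Then $\ord_qX_1\ge2$ and $\ord_pX_n\ge0$.

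At each node the two orders have sum at least $-2$. To see this, write $X=\sum c_{ij}(t)z_1^iz_2^j\,dz_2/z_2$ near a node $zw=t^l$. A term has order $i+j-1$ on the $z$ side and $-i-j-1$ on the $w$ side. The terms that survive on the two sides minimize $\ord_tc_{ij}$ and $\ord_tc_{ij}+l(i+j)$ respectively. So $i+j$ is no larger on the $w$ side than on the $z$ side. Therefore
\[
\sum_v(\ord_{p_v}X_v+\ord_{q_v}X_v)\ge2-2(n-1).
\]
Now expand $X_v$ in bases $s_i$ and $t_j$, each having distinct orders at $p_v$ and distinct orders at $q_v$. As in lemma \ref{regular}, the order at $p_v$ is attained by at least three terms $s_i\otimes t_j$, with distinct $i$ and distinct $j$. If $c_v\ge1$, then in one of these terms neither factor gives equality in \eqref{link}. So the $v$th summand is at most $-2$ if $c_v\le1$, and at most $0$ if $c_v=2$. The sum is then at most $-2(n-1)$, a contradiction.
\end{proof}

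\begin{cor}\label{rows}
If $e(Y)\ge0$, then the first $a$ rows of $P(Y)$ contain at most $\max(0,g-\kappa(Y))+a\,e(Y)$ boxes. The same holds for columns.
\end{cor}

\begin{proof}
Put $e=e(Y)$. Replace $L$ by $L(q_1+\dots+q_e-ep)$, with the $q_i$ arbitrary. This shortens each row by at most $e$, and raises the fiber dimension to at least $\min(g,\kappa(Y))$. If the fiber dimension is now $g$, the partition is empty. Otherwise proposition \ref{lowE} applies.
\end{proof}

\begin{cor}\label{irr}
If $g\ge2$ and $|P|\le g$, then $\cv_g(P)$ has at most one component.
\end{cor}

\begin{proof}
A component $Y$ has $\codim Y\le|P|\le g$. By proposition \ref{lowE}(1), it has codimension $|P|$ and $\kappa(Y)=0$. So $\cv_g(P)$ is Cohen--Macaulay, since Schubert varieties are. By proposition \ref{lowE}(2), its points are regular outside a subset of codimension $2$. Hence it is normal, and its components are disjoint.

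By properness, every component meets the fiber over a hyperelliptic curve marked at a Weierstrass point. There the set of orders $\alpha_i$ is stable under subtracting $2$, so every partition has the form $(j,j-1,\dots,1)$. Thus the fiber is a translate of some $W_{g-j}$, and is connected.
\end{proof}

\section{Tails, elliptic bridges and excess}\label{excess}

Call $\varepsilon(Y)=|P(Y)|-\codim Y$ the \emph{excess} of a subvariety $Y\subseteq\cj_g$. This section proves the following.

\begin{prop}\label{noExcess}
Let $k\ge1$ and $g\ge160k$. Then every $k$-essential subvariety $Y\subseteq\cj_g$ has $\varepsilon(Y)\le0$.
\end{prop}

The proof is at the end of the section. Until then, $Y\subseteq\cj_g$ is $k$-essential, $\varepsilon(Y)>0$, and we assume only that $g\ge3k+3$. Write $P=P(Y)$. By proposition \ref{lowE},
\begin{equation}\label{erange}
1\le e(Y)\le\kappa(Y)\le k ,
\end{equation}
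and so $f(Y)<k$. By lemma \ref{regular}, $P$ contains $(3,2,1)$.

We use two boundary divisors $\Delta$. Both consist of curves $C'\cup_{p'}B$ with $C'$ and $B$ smooth, carrying line bundles $(L',L_B)$. Let $\gamma$ be the genus of $B$.
\begin{itemize}
\item \emph{Tail:} $\gamma=3$ and $p\in C'$. We allow $p=p'$, in which case $p$ lies on a rational component inserted at the node. Then $\Delta=\cj'\times\cj_3$, where $\cj'$ is the space of tuples $(C',p,p',L')$. We identify the divisor $\{p=p'\}\subset\cj'$ with $\cj_{g-3}$.
\item \emph{Bridge:} $\gamma=1$ and $p\in B\setminus\{p'\}$. Then $\Delta=\cj_{g-1}\times\mathcal E$, where $\mathcal E$ is the $3$-dimensional space of tuples $(B,p',p,L_B)$.
\end{itemize}
For a component $D$ of $\ov Y\cap\Delta$, let $Y_D$ be the closure of its image in the first factor. Put $\phi(D)=\codim Y-\codim Y_D$. This is the codimension, in the second factor, of a general fiber of $D\to Y_D$.

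\begin{lemma}\label{start}
In both cases there is a component $D$ that dominates the moduli of the marked curve $B$, and such that $\phi(D)\ge\gamma$ and $Y_D\cap\cj_{g-\gamma}$ is $k$-essential.
\end{lemma}

\begin{proof}
Let $Z\subseteq\cm_{g,1}$ be the image of $Y$. Take the marked curve $B$ general, so that it occurs only in components $D$ that dominate its moduli. Apply proposition \ref{harer} with $G=\mathbf P^1\cup B$ or $G=B$. We get a $k$-essential subvariety $Z_0\subseteq\cm_{g-\gamma,1}$ with $Z_0\times\{B\}\subseteq\ov Z$. This lies in a component $Z'$ of the intersection of $\ov Z$ with the base of $\Delta$, and $Z'$ has codimension $\kappa(Y)$ in that base. Apply lemma \ref{spread}, assigning all of $f(Y)$ to $C'$. It gives a component $D$ whose image contains $Z'$, and whose fibers over $Z'$ have images of dimension at least $f(Y)$ in $\Pic(C')$. Then $\codim Y_D\le\kappa(Y)+g-\gamma-f(Y)$, and the image of $Y_D$ contains $Z_0$.
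\end{proof}

Write the limit of $L_n$ as $(L'_n,L_{B,n})$, twisting at the node so that $\deg L_{B,n}=\gamma-1$. For a tail this pair is $(L'(-np),L_B)$. For a bridge it is $(L'(-np'),L_B(np'-np))$. Let $a$ and $b$ be the general values of $h^0(L_n)$ and $h^1(L_n)$ on $Y$. Call a point of $\ov Y\cap\Delta$ with $p\ne p'$ \emph{$n$-sharp} if
\[
h^0(L'_n(\gamma p'))\le a\quad\text{and}\quad h^1(L'_n(-\gamma p'))\le b .
\]
This depends only on the image of the point in the first factor. Let $\Theta\subset\cj_3$ be the divisor $\{h^0>0\}$.

\begin{lemma}\label{theta}
On the normalization of a Zariski neighborhood in $\ov Y$ of the $n$-sharp points, there is an effective Cartier divisor $E$ whose support is the set of points over $\Delta$ with $h^0(L_{B,n})>0$. For a tail, $E\cdot T=\Theta\cdot T$ for every complete curve $T$ that lies over a single point of $\cj'$.
\end{lemma}

\begin{proof}
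Let $\pi$ be the universal curve, and let $\cb$ be the divisor swept out by $B$. Rigidify the universal line bundle along $p$. Let $\cl$ be the extension of $L_n$ that restricts to $L_{B,n}$ on $B$, and let $\cl^*=\omega_\pi\otimes\cl^{-1}$. The bundles $\cl((\gamma-1)\cb)$ and $\cl^*(\gamma\cb)$ have degree $0$ on $B$, so their sections on a nodal fiber are determined by their restrictions to $C'$. At a sharp point they therefore have at most $a$ and $b$ sections. By Grauert's theorem, near such points their direct images $\mathcal F$ and $\mathcal F'$ are locally free of ranks $a$ and $b$, and commute with base change. The line bundle
\[
(\det R\pi_*\cl)^{-1}\otimes\det\mathcal F\otimes\det\mathcal F'
\]
is canonically trivial off $\Delta$. Let $E$ be the divisor of this trivialization.

Along an arc, the order of $E$ is the sum of the lengths of three modules: the torsion of $R^1\pi_*\cl$, the quotient $\mathcal F/\pi_*\cl$, and the quotient $\mathcal F'/\pi_*\cl^*$. So $E$ is effective. Suppose that $h^0(L_{B,n})=0$. Then $\cl(i\cb)$ and $\cl^*((i+1)\cb)$ have no sections on $B$ for $i\ge0$, so the two quotients vanish. Also $\cl$ has $h^0(L_n')\le a$ sections on the special fiber, so there is no torsion. Conversely, if all three modules vanish, then a section of $\cl^*$ on the special fiber is determined by its restriction to $C'$. This forces $h^0(L_{B,n}^*)=0$, and so $h^0(L_{B,n})=0$.

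Along $T$, the bundles $\mathcal F$ and $\mathcal F'$ are trivial, and so is the contribution of $C'$ to $\det R\pi_*\cl$. The contribution of $B$ is $\co(-\Theta)$.
\end{proof}

Let $\mathsf H$ be the set of boxes $(i,j)$ with $\min(i,j)\le16$, and put $\hat\varepsilon(Y)=|P(Y)\cap\mathsf H|-\codim Y$. A \emph{descendant} of $Y$ is a $k$-essential subvariety $Y'$ in lower genus such that
\[
e(Y')\le e(Y)\quad\text{and}\quad|P(Y)\setminus P(Y')|\le\codim Y-\codim Y'.
\]
This relation is transitive. Neither $\varepsilon$ nor $\hat\varepsilon$ decreases on passing to a descendant.

\begin{lemma}\label{thick}
If the box $(16,16)$ is in $P$, then $Y$ has a descendant $Y'$ in genus $g-3$ with $e(Y')<e(Y)$ or $\hat\varepsilon(Y')\ge\hat\varepsilon(Y)+6$.
\end{lemma}

\begin{proof}
We use a tail. By Clifford's theorem, every partition that occurs in $\cj_3$ is contained in $(3,2,1)$. Equality holds on the $5$-dimensional locus $\mathcal H$ where $L_B=\co(2p')$ is a $\fg^1_2$. All other points are regular, by lemma \ref{regular}.

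Consider the components $D\not\subseteq\cj'\times\mathcal H$ such that $\phi(D)\ge3$ and $Y_D\cap\cj_{g-3}$ is $k$-essential. There is one by lemma \ref{start}. Choose one with $Y_D$ maximal, and let $Y'$ be a $k$-essential component of $Y_D\cap\cj_{g-3}$. The codimension of $Y'$ in $\cj_{g-3}$ is at most $\codim Y_D$, and it is smaller if $Y_D\subseteq\cj_{g-3}$.

Let $\mu$ be the partition of $(B,p',L_B)$ at a general point of $D$. By regularity, $|\mu|\le\phi(D)$. Take an arc in $Y$ that tends to this point. Let $V$ be the aspect of $H^0(L(mp))$, for $m\gg0$, on the component that contains $p$. Its shape contains $P$. Its orders at $p'$ satisfy $\beta_i\ge i-1-\mu_i$, so its defect is at most $|\mu|$. Apply lemma \ref{collide}, either directly or after letting $p'$ tend to $p$ in $Y_D$. We get $|P\setminus P(Y')|\le|\mu|$, so $Y'$ is a descendant. We have $e(Y')<e(Y)$ unless $\phi(D)=3$ and $Y_D\not\subseteq\cj_{g-3}$. Assume that we are in this case, and let $u\in Y_D$ be general.

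\emph{Claim: $u$ is not $n$-sharp for any $n$.} Suppose that it is. We argue as in the negativity lemma of birational geometry. Remove $\cj'\times\mathcal H$, and pass to the normalization in lemma \ref{theta}. Let $D_i$ be the components of the preimage of $\Delta$ that meet the fiber over $u$. Since $u$ is general and $Y_D$ is maximal, the image of each $D_i$ is dense in $Y_D$. So the fiber has pure dimension $10-3=7$, and each of its components lies on only one $D_i$. Choose $i$ that maximizes $w=\ord_{D_i}E/\ord_{D_i}\Delta\ge0$. Then $w\Delta-E$ is effective near the fiber, and its support does not contain $D_i$. Let $F$ be a component of the fiber of $D_i$ over $u$. It is finite over $\cj_3\setminus\mathcal H$.

Through a general point of $F$ there is a complete curve $T\subseteq F$ with $\Theta\cdot T>0$. Suppose first that $F$ dominates $\cm_3$. The boundary of the Satake compactification has codimension $2$, so a complete curve passes through a general point of $\cm_3$. Over it lies a complete surface in the closure of the image of $F$, which meets $\mathcal H$ in finitely many points. Take a general ample curve on this surface. It has positive degree against $\lambda_1$. It also has positive degree against $\Theta$, because $\Theta-\lambda_1/2$ is the nef class $\theta$, with a theta characteristic as origin. Suppose next that $F$ does not dominate $\cm_3$. Then its general fiber over $\cm_{3,1}$ has positive dimension. If the closure of that fiber meets $\mathcal H$, it does so in one point and has dimension at least $2$. So we can take $T$ in this fiber, where $\Theta$ is ample.

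On $T$, the divisor $\Delta$ restricts to $-\psi$, where $\psi$ is the cotangent class of $B$ at $p'$, which is nef. Hence
\[
0\le(w\Delta-E)\cdot T=-w\,\psi\cdot T-\Theta\cdot T<0 .
\]
This contradiction proves the claim.

Let $V^*$ be defined like $V$, but for $L^*$. Both have defect at most $3$. Consider the last boxes of rows $11,\dots,15$ and of columns $11,\dots,15$ of $P$. These are ten distinct boxes $(a,b)$, with $a,b\ge11$ and $(a+1,b+1)\in\mathsf H\setminus P$. For $n=b-a$, the general values of $h^0(L_n)$ and $h^1(L_n)$ are $a$ and $b$. By the claim, for each of the ten boxes,
\[
h^0(L'(-np+3p'))>a\quad\text{or}\quad h^0(L'^*(np+3p'))>b .
\]

Suppose first that for each box the space that is too large lies in $V$ or $V^*$, respectively. Then each of the ten boxes $(a+1,b+1)$ lies in the shape of $V$ or in the transposed shape of $V^*$. By lemma \ref{collide}, $P(Y')$ omits at most $6$ boxes of the union of these shapes. So $|P(Y')\cap\mathsf H|\ge|P\cap\mathsf H|+4$.

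Otherwise, by symmetry, we may assume that for one of the boxes there is a section $s$ of $L'(-np+3p')$ outside $V$. Regard $V+\mathbf Cs$ as a space of sections of $L'(p'-p)$, which has the same limit as $L'$ when $p'$ tends to $p$. Its orders at $p'$ are at least $-2,\beta_1+1,\beta_2+1,\dots$, so its defect is at most $5$. Row $a+1$ of its shape has length at least $b$, and row $i+1$ has length at least $P_i$ for $i>a$. So its shape extends each of the first $b$ columns of $P$ by a box. At least $11$ of these new boxes lie in $\mathsf H$. By lemma \ref{collide}, $|P(Y')\cap\mathsf H|\ge|P\cap\mathsf H|+11-5-3$.

In both cases we gain at least $3$ boxes in $\mathsf H$, while the codimension drops by $3$.
\end{proof}

The next lemma uses the torsion elliptic bridges of \cite{EH87} and \cite{P13}, to lower the genus rather than to raise it.

\begin{lemma}\label{thin}
If the box $(16,16)$ is not in $P$, then $Y$ has a descendant $Y'$ in genus $g-1$ or $g-2$ with $e(Y')<e(Y)$ or $\hat\varepsilon(Y')>\hat\varepsilon(Y)$.
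\end{lemma}

\begin{proof}
We use a bridge. Let $\mathcal E_n\subset\mathcal E$ be the irreducible divisor where $L_{B,n}$ is trivial. At a point of $\ov Y\cap\Delta$, let $P'$ be the partition of $C'$, and let $\Lambda$ be the set of $n$ with $L_{B,n}$ trivial. As in \eqref{semi}, $h^0(L_n)\le h^0(L'_n)+h^0(L_{B,n})$. So $P\setminus P'$ has at most one box on each diagonal in $\Lambda$, and none on other diagonals. These boxes are corners of $P$, because $\Lambda$ contains no two consecutive integers.

Take $D$ as in lemma \ref{start}. At a very general point of $D$, the class $p-p'$ is not torsion, so $|\Lambda|\le1$. Hence $Y_D$ is a descendant. It satisfies the lemma unless $\phi(D)=1$ and $P(Y_D)$ is $P$ with one corner removed. Assume this, and let $n_1$ be the diagonal of that corner. Then $D=Y_D\times\mathcal E_{n_1}$.

Suppose that $n_1$ is not the average of the largest and the smallest diagonals of corners of $P$. Let $n_2$ be whichever of these two is farther from $n_1$. Then $|n_1-n_2|\ge2$, and the progression $n_1+(n_2-n_1)\mathbf Z$ contains the diagonal of no third corner. Take a point of $D$ over a general point of $Y_D$, at which $p-p'$ has order exactly $|n_1-n_2|$. There $\Lambda$ is this progression. The point is $n_2$-sharp, because $P(Y_D)\subseteq P$ and $P$ has a corner on diagonal $n_2$. By lemma \ref{theta}, the point lies on a component $D'$ of $\ov Y\cap\Delta$ that is contained in $\cj_{g-1}\times\mathcal E_{n_2}$.

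We have $Y_{D'}\supseteq Y_D$. If equality held, then $D'$ would be $Y_D\times\mathcal E_{n_2}$, and $P\setminus P(Y_D)$ would lie on diagonal $n_2$, which is false. So $\phi(D')\ge2$. At a very general point of $D'$, the set $\Lambda$ is contained in the progression, so $|P\setminus P(Y_{D'})|\le2$. Thus $Y_{D'}$ is a descendant with smaller $e$.

Finally, suppose that $n_1$ is the average. Then we repeat the argument with $Y_D$ in place of $Y$. If $P$ is a rectangle, then $P(Y_D)$ has exactly two corners. If not, then $P(Y_D)$ has the same two extreme corners as $P$, and has no corner on diagonal $n_1$. So the exceptional case does not occur a second time.
\end{proof}

\begin{proof}[Proof of proposition \ref{noExcess}]
Suppose that $\varepsilon(Y)>0$. Apply lemmas \ref{thick} and \ref{thin} repeatedly, until the genus $g'$ is at most $3k+2$. At the start, $\hat\varepsilon\ge-(g+k)$. At the end, corollary \ref{rows} and \eqref{erange} give
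\[
\hat\varepsilon\le2(g'+16e)-(g'+e)\le M,\qquad\text{where }M=34k+2 .
\]
By \eqref{erange}, at most $k-1$ steps lower $e$, and together they lower the genus by at most $3(k-1)$. Among the other steps, let $G_1$ and $G_2$ be the total increases of $\hat\varepsilon$ that come from lemma \ref{thick} and from lemma \ref{thin}. These steps lower the genus by at most $G_1/2+2G_2$, and $G_1+G_2\le g+k+M$. Lemma \ref{thin} is used only when $\hat\varepsilon=\varepsilon>0$, so $G_2\le M$. Therefore
\[
g-(3k+2)\le3(k-1)+\tfrac12(g+k)+2M .
\]
This says that $g\le149k+6$, contrary to $g\ge160k$.
\end{proof}

\section{Special linear series}\label{series}

Put $a=r+1$ and $b=g-d+r$, and let $R$ be the rectangle with $a$ rows and $b$ columns. For $P\subseteq R$, define $P^c\subseteq R$ by $P^c_i=b-P_{a+1-i}$ for $1\le i\le a$. A subvariety $Y\subseteq\cw^r_{d,g}$ gives a subvariety
\[
\hat Y=\{(C,p,L((b-a)p)):(C,L)\in Y,\ p\in C\}\subseteq\cv_g(R).
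\]
Its codimension in $\cj_g$ equals that of $Y$ in the universal Picard variety.

Write $g=h_1+h_2$. Extend the universal Picard variety of degree $d$ over the curves $C_1\cup_{p_1=p_2}C_2$, where $C_i$ is smooth of genus $h_i\ge1$. We identify the new boundary divisor $\Delta$ with $\cj_{h_1}\times\cj_{h_2}$: the pair $(L_1,L_2)$ corresponds to the line bundle $\cl$ with restrictions $L_1(ap_1)$ and $L_2((1-b)p_2)$. Let $\ov\cw$ be the closure of $\cw^r_{d,g}$. The local model in the next lemma is close to Osserman's linked Grassmannian \cite{O}.

\begin{lemma}\label{local}
\begin{enumerate}
\item $\ov\cw\cap\Delta$ lies in the union of the sets $\cv_{h_1}(P)\times\cv_{h_2}(P^c)$, for $P\subseteq R$.
\item Let $u_1,u_2$ be regular points with partitions $P$ and $P^c$. Then $(u_1,u_2)$ is a smooth point of $\ov\cw$. Nearby, the scheme $\cw^r_{d,g}$ is smooth of codimension $ab$, and its points have exactly $a$ sections.
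\item Let $u_1,u_2$ have partitions $P\subseteq R$ and $Q^c$, where $Q$ is $P$ with one corner removed. Near $(u_1,u_2)$ there is a holomorphic function $y$, vanishing at that point, such that $\ov\cw\cap\{y=0\}\subseteq\cv_{h_1}(Q)\times\cv_{h_2}(Q^c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the versal deformation near the node as $zw=t$, with $z$ a coordinate on $C_1$, and trivialize $\cl$ there. Up to a power of $t$, the monomial $z^j$ is a section of $L_1$ of order $j-a$, and a section of $L_2$ of order $b-1-j$. So compatibility of the aspects of a limit $\fg^r_d$ shows that the partitions $P',P''$ at a point of $\ov\cw\cap\Delta$ satisfy $P'_i+P''_{a+1-i}\ge b$. This gives part 1.

Now let $u_1,u_2$ have partitions $P',P''\subseteq R$. Fix $m\gg0$. Choose general effective divisors $D_i$ on $C_i$ such that $\cl(D_i)$ has degree $h_i+m$ on $C_i$, and extend them to nearby curves. On the nodal curve, the coefficients of $1,z,\dots,z^m,w,\dots,w^m$ are coordinates on $H^0(\cl(D_1+D_2))$. The same is then true nearby. For $t\ne0$, this identifies $H^0(\cl(D_1+D_2))$ with $\mathbb H=\langle z^j:|j|\le m\rangle$. Put $K_1=H^0(\cl(D_2))$ and $K_2=H^0(\cl(D_1))$. The complex $K_1\oplus K_2\to\mathbb H$ computes the cohomology of $\cl$.

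In the basis $z^j$, the subspace $K_1$ extends holomorphically across $t=0$, as the direct image of $\cl(D_2+mC_2)$. On $t=0$ it is the space of jets of $H^0(L_1((a+m)p_1))$, so it gives the classifying map of $\cj_{h_1}$. In the same way, $K_2$ extends in the basis $w^{-j}$, and gives the classifying map of $\cj_{h_2}$. At $(u_1,u_2)$, their Schubert cells are indexed by the subsets $A_1=\{P'_i-i+a\}$ and $A_2=\{b-1+i-P''_i\}$ of $[-m,m]$.

Given a matrix $(c_{ij})$, consider the endomorphism of $\mathbb H$ with matrix $(c_{ij}t^{\max(0,j-i)})$ in the basis $z^j$. In the basis $w^{-j}$ it has matrix $(c_{ij}t^{\max(0,i-j)})$. At $t=0$ these two matrices are triangular with independent unipotent parts, so they act transitively on the product of the two cells. By the implicit function theorem, we can choose the $c_{ij}$ holomorphically so that the endomorphism is invertible and moves $K_1$ and $K_2$ into the opposite cells:
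\[
K_1=\Bigl\langle z^j+\sum_{i<j,\ i\notin A_1}x_{ij}z^i:\ j\in A_1\Bigr\rangle,\qquad
K_2=\Bigl\langle w^{-j}+\sum_{i>j,\ i\notin A_2}y_{ij}w^{-i}:\ j\in A_2\Bigr\rangle .
\]
This does not change $\dim(K_1\cap K_2)$ for $t\ne0$, nor the two partitions for $t=0$.

Since $P',P''\subseteq R$, we have $K_1=\langle z^j:j<0\rangle\oplus K_1'$ and $K_2=K_2'\oplus\langle z^j:j\ge a+b\rangle$. Here $K_1'$ and $K_2'$ are $a$-dimensional spaces of polynomials of degree less than $a+b$. So for $t\ne0$, the scheme $\cw^r_{d,g}$ is defined by $K_1'=K_2'$. Let $A_i'=A_i\cap[0,a+b-1]$.

In part 2, $A_1'=A_2'$, and the equations say that all $x_{ij}$ and $y_{ij}$ vanish. By regularity, these $ab$ functions together with $t$ are part of a coordinate system. This proves part 2.

In part 3, $A_2'$ is obtained from $A_1'$ by replacing one element $l$ by $l-1$. If $K_1'=K_2'$, then this space has highest exponents $A_1'$ and lowest exponents $A_2'$. A basis adapted to both flags must then consist of monomials and one binomial in $z^{l-1}$ and $z^l$. Thus on $\ov\cw$ all the $x_{ij}$ and $y_{ij}$ vanish except $x=x_{l-1,l}$ and $y=y_{l,l-1}$, and these satisfy $xy=t$. Where $y=0$ we have $t=0$, the second partition is $Q^c$, and the first is $P$ or $Q$.
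\end{proof}

We need one regular point with partition $R$ in a genus well below $g$. It is built from bricks, as in \cite{P23}.

\begin{lemma}\label{lego}
If $a,b\ge2$ and $h\ge\frac23ab+1$, then $\cj_h$ has a regular point whose partition is the $a\times b$ rectangle.
\end{lemma}

\begin{proof}
Say that $a\times b$ \emph{occurs} in genus $h$ if there is such a point. By duality this is symmetric in $a$ and $b$. A line bundle with $h^0=a$ and $h^1=b$, twisted to degree $h-1$ at a general point, has the $a\times b$ rectangle as its partition there. It is regular if the scheme $\cw$ is smooth of codimension $ab$ at this line bundle. So by lemma \ref{local}(2), if $a\times b_i$ occurs in genus $h_i$ for $i=1,2$, then $a\times(b_1+b_2)$ occurs in genus $h_1+h_2$. Taking $b_2=0$ shows that the genus can always be raised.

The trivial bundle shows that $1\times b$ occurs in genus $b$, and a $\fg^1_2$ shows that $2\times b$ occurs in genus $b+1$; both points are regular by lemma \ref{regular}. Assume that $a\le b$. Then $a\times b$ occurs in genus $a(b+1)/2$ if $a$ is even, and in genus $(ab+a+b-1)/2$ if $a$ is odd. Both numbers are at most $\frac23ab+1$.
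\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $k_0=\lfloor g/500\rfloor\ge1$, $h_1=160k_0$ and $h_2=g-h_1$. Since $ab=g-\rho\le g+k_0$, we have $h_2\ge\frac23ab+1$. Fix a regular point $u\in\cj_{h_2}$ with partition $R$. By lemma \ref{regular}, for each $Q\subseteq R$ a unique component $U(Q)$ of $\cv_{h_2}(Q)$ passes through $u$. It has codimension $|Q|$ and general partition $Q$, and $U(Q')\subseteq U(Q)$ when $Q'\supseteq Q$.

Let $Y$ be a component of $\cw^r_{d,g}$ whose image in $\cm_g$ has codimension $k\le k_0$. By the Brill--Noether theorem, $k\ge1$. By propositions \ref{harer} and \ref{noExcess}, $\hat Y$ is $k$-essential and has codimension exactly $ab$. So every component of $\ov Y\cap\Delta$ has codimension $ab$ in $\Delta$. Say that $Y$ \emph{reaches} $P\subseteq R$ if
\[
\ov Y\supseteq Y_1\times U(P^c)
\]
for some $k$-essential subvariety $Y_1\subseteq\cj_{h_1}$ with $P(Y_1)=P$ and $\codim Y_1=|P|$.

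\emph{$Y$ reaches some partition.} Apply proposition \ref{harer}(2) to the image of $\hat Y$, with $G$ a general smooth curve, and forget the point $p$. By properness, we obtain a component $D$ of $\ov Y\cap\Delta$ with the following property. If $Y_1$ and $Y_2$ are the closures of its two projections, then $Y_1$ is $k$-essential and $\kappa(Y_2)=0$. By lemma \ref{local}(1), there is a $P$ with $P(Y_1)\supseteq P$ and $P(Y_2)\supseteq P^c$. Propositions \ref{noExcess} and \ref{lowE} give
\[
ab=\codim D\ge\codim Y_1+\codim Y_2\ge|P(Y_1)|+|P(Y_2)|\ge|P|+|P^c|=ab .
\]
So equality holds throughout, and $D=Y_1\times Y_2$. Also $|P^c|=\codim Y_2\le h_2$. By corollary \ref{irr}, $Y_2=U(P^c)$.

\emph{If $Y$ reaches $P$, and $Q$ is $P$ with a corner removed, then $Y$ reaches $Q$.} Take a general point of $Y_1\times U(Q^c)\subseteq\ov Y$, and let $y$ be as in lemma \ref{local}(3). The equation $y=0$ cuts out a divisor in $\ov Y$ through this point. So the point lies on a component $D'$ of $\ov Y\cap\Delta$ that is contained in $\cv_{h_1}(Q)\times U(Q^c)$. Since the point is general, the closure $Y_1'$ of the first projection of $D'$ contains $Y_1$, and so it is $k$-essential. The same chain of inequalities shows that $D'=Y_1'\times U(Q^c)$, with $P(Y_1')=Q$ and $\codim Y_1'=|Q|$.

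It follows that $Y$ reaches the empty partition. That is, $\ov Y$ contains $\cj_{h_1}\times\{u\}$. By lemma \ref{local}(2), a general point of this set is a smooth point of $\ov\cw$. The set does not depend on $Y$, so there is at most one component $Y$ of the kind considered. The same lemma shows that $Y$ is generically smooth of dimension $4g-3-ab=3g-3+\rho$, and that its general member has exactly $r+1$ sections.

Finally, $\cm^r_{d,g}$ is nonempty by lemma \ref{lego}. By Steffen's theorem, each of its components has codimension at most $-\rho\le k_0$. So each of them is the image of such a component $Y$. Hence $Y$ exists and $\cm^r_{d,g}$ is its image. Comparing dimensions shows that $\cm^r_{d,g}$ has codimension exactly $-\rho$, and that $Y$ is generically finite over it.
\end{proof}

\begin{proof}[Proof of corollary \ref{whole}]
Let $Y$ be any component of $\cw^r_{d,g}$, and let $k$ be the codimension of its image. We have $e(\hat Y)\le ab-g=-\rho$. Since $ab>g$, proposition \ref{lowE} gives $e(\hat Y)\ge1$. By corollary \ref{rows},
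\[
g-\rho=ab\le\max(0,g-k)-(r+1)\rho .
\]
So $\min(k,g)\le-r\rho\le g/500$. Thus $Y$ is the component described in theorem \ref{main}.
\end{proof}

\end{document}
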